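\documentclass[leqno,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\huge\textbf{Modular Forms of Singular Weight\\[1ex] for Orthogonal Groups}}

\bigskip
Claude. Autonomous unpublished manuscript
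\end{center}

\begin{abstract}
We study holomorphic modular forms of the singular weight $k=n/2-1$ for orthogonal groups of signature $(n,2)$. For odd $n\geq 7$ we prove that they all vanish. For even $n$ we show that the Hecke eigenvalues of their boundary values come from elliptic eigenforms of weight $k$. For the even unimodular lattices we construct all such forms by an explicit lift and determine the dimension. As an application, the modular variety of the even unimodular lattice is of general type for every $n\geq 26$.
\end{abstract}

\section{Introduction}

Singular Siegel modular forms are well understood through their relation to theta series (cf. Freitag \cite{F}). For orthogonal groups of signature $(n,2)$ the singular weight is $k=n/2-1$, and non-constant modular forms of smaller weight do not exist. Forms of this weight appear in several places, among them
\begin{itemize}
\item the denominator function $\Phi_{12}$ of the fake monster algebra, found by Borcherds \cite{B1},
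\item the classification of Borcherds products by Scheithauer \cite{Sch} and by Wang and Williams \cite{WW},
\item the additive lifts of Gritsenko \cite{G} and Borcherds \cite{B2},
\item the Kodaira dimension of moduli spaces of K3 surfaces \cite{GHS1}.
\end{itemize}
These works deal with forms that arise from the additive or the multiplicative lift. To our knowledge the full space has not been described. It was open whether the singular weight is attained for all $n$. The space was not known even for the even unimodular lattices $II_{n,2}$, where the additive lift gives one form and $\Phi_{12}$ is the only product.

We first show that the singular weight is never attained for odd $n\geq7$, for any arithmetic group and any multiplier system of finite order (Theorem 1). For even $n$ and any congruence subgroup we find the Hecke eigenvalues that can occur at the boundary (Theorem 2). For $II_{n,2}$ we prove the converse and obtain every form from an explicit Fourier series (Theorem 3). The forms for $O^+(II_{n,2})$ with trivial character correspond to $\Mcal_k(SL_2(\Z))$, and those with character $\det$ to $\Scal_k(SL_2(\Z))$ (Theorem 4). Thus $\Phi_{12}$ is the first member of an infinite family. Finally we show that the modular variety of $II_{n,2}$ is of general type for $n\geq26$. Gritsenko, Hulek and Sankaran \cite{GHS3} had proved this for $n\geq42$.

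As in the lifts of Gritsenko \cite{G} and Ikeda \cite{I}, modularity is checked on the Fourier-Jacobi coefficients. Theorems 4 and 5 use Arthur's multiplicity formula when $n\geq34$. Nothing else depends on it. For even $n$ and lattices that are not unimodular we only prove necessary conditions, and we do not decide existence for $n=5$.

\section{The singular weight}

Let $V$ be a rational quadratic space of signature $(n,2)$, $n\geq5$, and put $k=n/2-1$. By Meyer's theorem $V$ is the sum of a hyperbolic plane and
\[
V_1=\Q\times V_0\times\Q,\qquad Q_1(l,x,m)=Q(x)-lm,
\]
where $(V_0,Q)$ is positive definite of dimension $2k$. We write $(x,y)=Q(x+y)-Q(x)-Q(y)$ and $\e(t)=e^{2\pi it}$. Let
\[
\Hcal=\{(\tau,z,\omega)\in\C\times V_0(\C)\times\C;\ \im\tau>0,\ \im\tau\im\omega>Q(\im z)\}
\]
be the associated tube domain and $O^+(V)$ the group of rational isometries preserving it. This group acts on functions by $F\mapsto F|_k\gamma$, up to sign if $2k$ is odd. It contains $SL_2(\Q)$, acting on $(\tau,z)$ as for Jacobi forms. It also contains the group $O^+(V_1)$ of isometries of $V_1$ that preserve
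\[
\Ccal=\{\lambda=(l,x,m)\in V_1;\ \lambda\neq0,\ lm=Q(x),\ l,m\geq0\}.
\]
For $\gamma$ in the principal congruence subgroup $\Gamma(4)\subset SL_2(\Z)$ we fix the sign by using the factor of automorphy of $\vartheta^{2k}$, where $\vartheta(\tau)=\sum_{r\in\Z}\e(r^2\tau)$.

Let $\Sing(V)$ consist of the holomorphic functions $F$ on $\Hcal$ such that some power $F^t$ is invariant in weight $tk\in\Z$ under some arithmetic subgroup of $O^+(V)$. This covers all multiplier systems of finite order. Any two of them agree on a subgroup of finite index. Hence $\Sing(V)$ is a vector space, and it is stable under $O^+(V)$.

It is well known (cf. \cite{B1}, \S3) that $F\in\Sing(V)$ has a Fourier expansion
\begin{gather*}\tag{1}
F(\tau,z,\omega)=\alpha_F(0)+\sum_{\lambda\in\Ccal}\alpha_F(\lambda)\,\e(l\tau+(x,z)+m\omega)=\sum_{m\geq0}\phi_m(\tau,z)\,\e(m\omega).
\end{gather*}
The group $O^+(V_1)$ acts by permuting the coefficients. For $m>0$ we have
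\begin{gather*}\tag{2}
\phi_m(\tau,z)=\sum_{x\in V_0}c_m(x)\,\e\bigl(Q(x)\tau/m+(x,z)\bigr),\qquad c_m(x)=\alpha_F(Q(x)/m,x,m).
\end{gather*}
The function $c_m$ is supported on a lattice and periodic under a sublattice. So $\phi_m$ is a theta series. We put $\lambda_0=(0,0,1)$ and call
\[
\partial F(\omega)=\sum_{m\geq0}\alpha_F(m\lambda_0)\,\e(m\omega)
\]
the \textit{boundary value} of $F$. The stabilizer of the corresponding boundary curve in $SO(V)$ has the Levi subgroup $GL_2\times SO(V_0)$. In particular $\partial\Sing(V)$ is stable under $GL_2^+(\Q)$.

\begin{lemma}
Let $F\in\Sing(V)$.
\begin{enumerate}[a)]
\item If $F\neq0$, then $\partial(F|_k\gamma)\neq0$ for some $\gamma\in SO^+(V_1)$.
\item $F$ is invariant under $\Gamma(N)$ for some $N$, and $\partial F$ is an elliptic modular form of weight $k$ for a congruence subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
a) As $k>0$, the function $F$ is not constant. By Witt's theorem $SO^+(V_1)$ is transitive on $\Ccal$.

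b) $F$ is invariant under a subgroup $\Gamma'\subset\Gamma(4)$ of finite index. Among the groups $\Gamma'\Gamma(N')$ with $4\mid N'$ there is a smallest one, say $\Gamma'\Gamma(N)$. Each theta series $\phi_m$, $m>0$, is invariant under $\Gamma'$ and under some $\Gamma(N')$, hence under $\Gamma(N)$.

For $\gamma\in\Gamma(N)$ the Fourier expansion of $F|_k\gamma-F\in\Sing(V)$ is therefore supported on the vectors $(l,0,0)$. Every arithmetic subgroup of $O^+(V_1)$ moves $(1,0,0)$ off this line. So $F|_k\gamma-F$ is constant, and therefore zero.

Now apply this to the form $F(\omega,z,\tau)$, whose coefficient $\phi_0$ is $\partial F$. Holomorphy at the cusps follows from (1) for the translates of $F$.
\end{proof}

We will use the following theorem of Vign\'eras \cite{V} (cf. also \cite{Br}). Suppose that a non-zero modular form of half-integral weight for $\Gamma_0(N)$, with a Dirichlet character, has its Fourier coefficients supported on finitely many square classes. Then its weight is $1/2$ or $3/2$.

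\begin{theorem}
If $n\geq7$ is odd, then $\Sing(V)=\{0\}$.
\end{theorem}

\begin{proof}
Let $F\in\Sing(V)$, take $N$ from Lemma 1, and let $m>0$. The function $\phi_m(\tau,0)$ is a linear combination of theta series of cosets of a lattice for the form $Q/m$. Its constant term is $\alpha_F(m\lambda_0)$.

Let $N'$ be a sufficiently divisible multiple of $N$. Take
\[
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\Z),\qquad b\equiv c\equiv0\bmod N',\quad d>0.
\]
By \cite{Sh}, Proposition 2.1, the matrix $\gamma$ multiplies each coset by $a$, and the series by the symbol
\[
\Bigl(\frac{\delta\,m^{2k}}{d}\Bigr),\qquad \delta=2^{2k}\det V_0.
\]
As $2k$ is odd, this is the value at $d$ of the character of $\Q(\sqrt{\delta m})$. Every positive $d\equiv1\bmod N$ prime to $N'$ occurs in such a matrix, and then $\gamma\in\Gamma(N)$.

We compare constant terms in $\phi_m|_k\gamma=\phi_m$. If $\alpha_F(m\lambda_0)\neq0$, the conductor of $\Q(\sqrt{\delta m})$ must divide $N$. Hence every element of $\partial\Sing(V)$ is supported on finitely many square classes.

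Suppose that $\Sing(V)\neq\{0\}$. By Lemma 1 and the stability under $GL_2^+(\Q)$, the space $\partial\Sing(V)$ contains a non-zero form for some $\Gamma_1(N)$. It then contains one for $\Gamma_0(N)$ with a character. Vign\'eras' theorem gives $k\leq3/2$, that is $n\leq5$.
\end{proof}

Wang and Williams \cite{WW} showed that a holomorphic Borcherds product of singular weight requires $n\leq20$ or $n=26$. The multiplier systems of Borcherds products have finite order, so we can add

\begin{corollary}
If a lattice of signature $(n,2)$, $n\geq6$, carries a holomorphic Borcherds product of singular weight, then $n$ is even.
\end{corollary}

\section{Hecke operators}

From now on $n$ is even, so that $k\geq2$ is an integer. Let $\chi$ be the character of $\Q(\sqrt D)$, where $D=(-1)^k\det V_0$. In $SO(V_1)$ we have the elements
\[
\eta(y):(l,x,m)\mapsto(l+(x,y)+mQ(y),\,x+my,\,m),\qquad t(a):(l,x,m)\mapsto(l/a,x,am).
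\]
Let $R$ be the unipotent radical of the stabilizer of $\lambda_0$ in $SO(V_1)$.

Let $p$ be a prime such that the set $\Lcal_p$ of even unimodular lattices in $V_{0,p}=V_0\otimes\Q_p$ is not empty. The group $SO(V_{0,p})$ is transitive on $\Lcal_p$. Given $M\in\Lcal_p$ we put $M_1=\Z_p\times M\times\Z_p$. For $y\in V_{0,p}$ let $j(y)$ be the least integer $j$ with $p^j(Q(y),y,1)\in M_1$, and let
\begin{gather*}\tag{3}
M_y=\{x-my;\ x\in M,\ m\in\Z_p,\ (x,y)-mQ(y)\in\Z_p\}.
\end{gather*}
Both depend only on $y$ modulo $M$ and up to units. The lattice $M_y$ is the image of $\eta(-y)M_1\cap\lambda_0^\perp$ in $V_{0,p}$. So the Iwasawa decomposition reads
\begin{gather*}\tag{4}
\eta(-y)\in R(\Q_p)\,t(p^{j(y)})\,h_y\,SO(M_1),\qquad h_y\in SO(V_{0,p}),\quad h_yM=M_y.
\end{gather*}
We define Hecke operators on functions $\varphi:\Lcal_p\to\C$ by
\[
N_j\varphi(M)=\sum_{y\in V_{0,p}/M,\ j(y)=j}\varphi(M_y).
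\]
Thus $N_1$ is $p-1$ times Kneser's neighbour operator.

Let $\varphi$ be an eigenfunction of the spherical Hecke algebra of $SO(V_{0,p})$, with Satake parameter $s_p\in O_{2k}(\C)$. Put $P_p(X)=\det(1-Xs_p)$. By (4) the generating series of the $N_j$ is the standard intertwining integral for the Levi subgroup $GL_1\times SO(V_0)$ of $SO(V_1)$. The formula of Gindikin and Karpelevich \cite{L} therefore says
\begin{gather*}\tag{5}
\sum_{j\geq0}N_j\varphi\,X^j=\frac{P_p(p^{k-1}X)}{P_p(p^kX)}\,\varphi.
\end{gather*}

Now let $G=SO(V)$ and let $K\subset G(\A_f)$ be compact and open. An \textit{adelic form} of weight $k$ and level $K$ is a family of holomorphic functions $F_g$, $g\in G(\A_f)$, on $\Hcal$ with
\[
F_{\gamma g\kappa}|_k\gamma=F_g\quad\text{for }\gamma\in SO^+(V),\ \kappa\in K.
\]
Every modular form for $SO^+(V)\cap K$ is the member $F_1$ of such a family.

Fix a lattice $L\subset V_0$. Let $\Sigma$ be a finite set of primes with the following property for $p\notin\Sigma$: we have $L_p\in\Lcal_p$, and $K$ contains the stabilizer of $\Z_p^2\times L_p\times\Z_p^2$ in $G(\Q_p)$. The function
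\[
(a,h)\mapsto\partial F_{ah}\quad\text{on }GL_2(\A_f)\times SO(V_0)(\A_f)
\]
is an adelic elliptic modular form of weight $k$ in $a$ and an automorphic form in $h$. We decompose it into simultaneous eigenforms of the Hecke operators outside $\Sigma$. Each non-zero component belongs to a normalized newform $f=\sum a_f(m)q^m$, cuspidal or not, and to a system of Satake parameters $(s_p)$. We then say that $(f,(s_p))$ \textit{occurs at the boundary}. Write
\[
\sum_{r\geq0}a_f(p^r)X^r=\frac1{E_p(X)},\qquad E_p(X)=(1-\beta X)(1-\beta'X),
\]
and set $a_f(p^r)=0$ for $r<0$.

\begin{theorem}
Let $(f,(s_p))$ occur at the boundary of an adelic form of weight $k$, and let $p\notin\Sigma$.
\begin{enumerate}[a)]
\item If $\chi(p)=1$, then
\begin{gather*}\tag{6}
P_p(X)=\prod_{i=0}^{k-1}E_p(p^{-i}X).
\end{gather*}
\item If $\chi(p)=-1$ and $f$ is a cusp form, then $a_f(p)=0$.
\end{enumerate}
\end{theorem}

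\begin{proof}
Put $W(g)=\alpha_{F_g}(\lambda_0)$. Then $\alpha_{F_g}(\gamma\lambda_0)=W(\gamma^{-1}g)$ for $\gamma\in SO^+(V_1)$. In particular $W$ is left invariant under $SO(V_0)$ and under $R(\Q)$, hence under $R(\A_f)$.

Let $g_p=1$ and $m=p^r$. We regard the function $c_m$ attached to $F_g$ in (2) as a Schwartz function on $V_0(\A_f)$. Then
\[
c_m(x)=W\bigl(t(m)^{-1}\eta(-x/m)g\bigr).
\]
At $p$ it is supported on the $x$ with $j(x/m)\leq r$ and periodic under $mL_p$. The theta series $\phi_m$ is invariant under a group $\Gamma(N)$ with $p\nmid N$. So $c_m$ is fixed by $SL_2(\Z_p)$ in the Weil representation of $Q/m$. The Weyl element acts by the Fourier transform at $p$ times the Weil index $\chi(p)^r$. Evaluating at $0$ we get
\[
\sum_{x\in L_p/mL_p}c_m(x)=\chi(p)^rp^{rk}c_m(0).
\]
We insert (4) and absorb the part of $t(m)^{-1}$ away from $p$ into $g$. Writing $t_p$ for the torus at $p$, we obtain
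\begin{gather*}\tag{7}
\sum_{j=0}^r\ \sum_{j(y)=j}W\bigl(t_p(p^{j-r})h_yg\bigr)=\chi(p)^rp^{rk}\,W\bigl(t_p(p^{-r})g\bigr)\quad\text{whenever }g_p=1.
\end{gather*}

Now restrict $W$ to $GL_2(\A_f)\times SO(V_0)(\A_f)$. It is the sum of the first Fourier coefficients $W'$ of the eigencomponents. Each of these satisfies
\[
W'(t_p(p^{-r})g)=a_f(p^r)W'(g)\quad\text{for }g\in GL_2(\A_f^p)\times SO(V_0)(\A_f),
\]
where $\A_f^p$ denotes the finite adeles away from $p$. In particular $W'$ does not vanish on this group. By weak approximation for $SO(V_0)$, the identity (7) holds on the whole of this group, with the inner sum read as $N_j$. By strong multiplicity one the functions $W'$ have distinct systems of eigenvalues there. So they are linearly independent, and (7) holds for each of them. Together with (5) this gives
\begin{gather*}\tag{8}
\frac{P_p(p^{k-1}X)}{P_p(p^kX)}=\frac{E_p(X)}{E_p(\chi(p)p^kX)}.
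\end{gather*}

a) The right side of (6) also satisfies (8). So the quotient of the two sides of (6) is invariant under $X\mapsto pX$. It is therefore constant and equal to $1$.

b) In each coset of $p^{\Z}$ in $\C^\times$, the left side of (8) has as many zeros as poles. Hence $\beta'\in-\beta p^{\Z}$. Deligne's theorem gives $|\beta|=|\beta'|$, so $\beta'=-\beta$.
\end{proof}

A cuspidal newform of weight at least $2$ can only have complex multiplication by an imaginary quadratic field \cite{R}. This yields

\begin{corollary}
Suppose that $D$ is not a square. If $k$ is odd, every cusp form that occurs at the boundary has complex multiplication by $\Q(\sqrt D)$. If $k$ is even, only Eisenstein series occur.
\end{corollary}

\section{The lift}

Let $k\equiv0\bmod4$, let $L$ be the sum of $k/4$ copies of $E_8$, and put $L_1=\Z\times L\times\Z$. Adding a hyperbolic plane to $L_1$ gives $II_{n,2}$. We set
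\[
\Gamma_n=SO^+(II_{n,2}),\qquad\widehat\Gamma_n=O^+(II_{n,2}).
\]
Let $\Lcal$ be the set of even unimodular lattices in $V_0=L\otimes\Q$. Let $\Acal$ be the finite-dimensional space of $SO(V_0)$-invariant functions on $\Lcal$. It has a basis of Hecke eigenfunctions. For a normalized eigenform $f\in\Mcal_k(SL_2(\Z))$ let $\Acal(f)$ be the span of the eigenfunctions that satisfy (6) for all $p$.

If $f$ is the Eisenstein series, then $\Acal(f)$ consists of the constants. Indeed the constants satisfy (6). Conversely, by (5) the operator $N_1$ acts on $\Acal(f)$ by $(p^k-1)(p^{k-1}+1)$, which is its number of terms. Any two lattices in $\Lcal$ are joined by a chain of neighbours, so the maximum principle applies.

Fix $f$ and $p$, and note that $\beta\beta'=p^{k-1}$. For $\varphi:\Lcal_p\to\C$, $M\in\Lcal_p$ and $r\geq0$ we define functions on $M/p^rM$ by
\begin{gather*}\tag{9}
c(x)=a_f(p^{r-j(y)})\,\varphi(M_y),\quad y=x/p^r,\qquad
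\widehat c(x)=p^{-rk}\sum_{x'}c(x')\,\e\bigl((x,x')/p^r\bigr).
\end{gather*}
We call $\varphi$ \textit{self-dual at $p$} if $\widehat c=c$ for all $M$ and $r$. The same definition applies to $\varphi\in\Acal$, where $M\in\Lcal$ is changed only at $p$.

\begin{lemma}
Let $L_p=Y'\oplus Y$ with totally isotropic summands. For $M\in\Lcal_p$ define $\iota(M)\in\Z$ by the generalized index $[M\cap\Q_pY:Y]=p^{\iota(M)}$. Then $\varphi_Y(M)=\beta^{\iota(M)}$ is a Hecke eigenfunction, and it is self-dual at $p$.
\end{lemma}

\begin{proof}
The stabilizer of $\Q_pY$ is transitive on $\Lcal_p$. It acts on $\varphi_Y$ by a character, and this determines $\varphi_Y$ up to a scalar. Hence $\varphi_Y$ is an eigenfunction, and it is enough to treat $M=L_p$.

Write $x=u+w$ with $u\in Y'$ and $w\in Y$. Let $p^b=\gcd(u,p^r)$. The lattice
\[
Y_u=\{w'\in Y;\ (u,w')\equiv0\bmod p^r\}
\]
has index $p^{r-b}$ in $Y$. Put $d=r-j(y)$. Then $p^d$ is the content of $((u,w)/p^r,x,p^r)$. For $i\geq0$ we therefore have
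\[
d\geq i\iff i\leq b\ \text{ and }\ w\in p^iY_u.
\]
From (3) we read off
\[
M_y\cap\Q_pY=Y_u+\Z_p\,p^{-b}w.
\]
If $d\geq0$, the element $p^{-b}w$ has order $p^{b-d}$ modulo $Y_u$. So $\iota(M_y)=2b-d-r$. Since $a_f(p^d)=\beta^d\sum_{i=0}^d(\beta'/\beta)^i$, we get for all $x$
\[
c(u+w)=\beta^{2b-r}\sum_{i=0}^b(\beta'/\beta)^i\,\mathbf 1_{p^iY_u}(w).
\]

Now consider the partial Fourier transform
\[
\widetilde c(u,u')=\sum_{w\in Y/p^rY}c(u+w)\,\e\bigl((u',w)/p^r\bigr),\qquad u,u'\in Y'/p^rY'.
\]
For $i\leq b$ the group $p^iY_u/p^rY$ has order $p^{(r-i)k-r+b}$. Its annihilator consists of the $u'$ with $p^iu'\in\langle u\rangle$. Let $p^h$ be the order of $\langle u,u'\rangle$. As $\langle u\rangle$ has order $p^{r-b}$, the condition on $u'$ means $i\geq h-r+b$. Using $p^{-k}\beta'/\beta=(p\beta^2)^{-1}$ we find
\[
\widetilde c(u,u')=\beta^{2b-r}\sum_{i=h-r+b}^{b}(\beta'/\beta)^i\,p^{(r-i)k-r+b}=\beta'^{\,r}\sum_{i=0}^{r-h}(p\beta^2)^i.
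\]
This depends only on $h$. Hence $\widetilde c(u,u')=\widetilde c(u',-u)$, and Fourier inversion gives $\widehat c=c$.
\end{proof}

Positivity carries this over to automorphic forms.

\begin{lemma}
For a Hecke eigenfunction $\varphi\in\Acal$ and a prime $p$ the following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\varphi$ is self-dual at $p$.
\item $\varphi$ satisfies $(6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) $\Rightarrow$ (ii) The equation $\widehat c(0)=c(0)$ says
\[
\sum_{j=0}^ra_f(p^{r-j})N_j\varphi=p^{rk}a_f(p^r)\varphi.
\]
By (5) this is (8), which implies (6). The argument is local, so it also applies to $\varphi_Y$.

(ii) $\Rightarrow$ (i) The polynomial $P_p$ determines $s_p\in SO_{2k}(\C)$ up to conjugation by $O_{2k}(\C)$. The outer conjugation is induced by a reflection in $O(L_p)$. After applying such a reflection to $Y$ if necessary, $\varphi$ and $\varphi_Y$ have the same eigenvalues at $p$.

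Fix $r$ and put $\Dcal\varphi(M,x)=\widehat c(x)-c(x)$. This operator maps functions on $\Lcal_p$ to functions on pairs $(M,x)$. It commutes with $SO(V_{0,p})$, and its matrix has finitely many non-zero entries in each row and column. If $\Dcal^*$ is the conjugate transpose, then $\Dcal^*\Dcal$ belongs to the Hecke algebra at $p$. It annihilates $\varphi_Y$ by Lemma 2, so it annihilates $\varphi$. Summing over the proper classes in $\Lcal$ we get
\[
\sum_M\frac1{|SO(M)|}\sum_x|\Dcal\varphi(M,x)|^2=\sum_M\frac{\Dcal^*\Dcal\varphi(M)\,\overline{\varphi(M)}}{|SO(M)|}=0.
\]
Hence $\Dcal\varphi=0$.
\end{proof}

For $\lambda\in\Ccal\cap L_1$ let $d(\lambda)$ be its content. Choose $\gamma\in SO^+(V_1)$ with $\gamma\lambda\in\Q\lambda_0$, and let $L(\lambda)\in\Lcal$ be the image of $\gamma L_1\cap\lambda_0^\perp$ in $V_0$. Its proper class does not depend on $\gamma$, and it only depends on the $SO^+(L_1)$-orbit of $\lambda$. If $\lambda=(l,x,m)$ with $m>0$, we may take $\gamma=\eta(-x/m)$. Then $L(\lambda)$ is given at every prime by (3) with $y=x/m$. For $\varphi\in\Acal(f)$ we define
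\begin{gather*}\tag{10}
F_{f,\varphi}=a_f(0)\varphi(L)+\sum_{\lambda\in\Ccal\cap L_1}a_f(d(\lambda))\,\varphi(L(\lambda))\,\e(l\tau+(x,z)+m\omega).
\end{gather*}
The coefficients grow polynomially, so the series is holomorphic on $\Hcal$.

\begin{theorem}
The map
\[
\bigoplus_f\Acal(f)\to\Mcal_k(\Gamma_n),\qquad(\varphi_f)\mapsto\sum_fF_{f,\varphi_f},
\]
is an isomorphism, where $f$ runs through the normalized eigenforms in $\Mcal_k(SL_2(\Z))$.
\end{theorem}

\begin{proof}
We first show that (10) is modular. It is invariant under the translations by $L_1$ and under $SO^+(L_1)$. Its coefficient $\phi_0$ is a multiple of $f$, because $\varphi$ is constant if $a_f(0)\neq0$.

For $m>0$ the function $c_m$ is defined on $L/mL$ and supported on $Q(x)\equiv0\bmod m$. By the theta transformation formula, $\phi_m$ is invariant under $SL_2(\Z)$ as soon as
\[
c_m(x)=m^{-k}\sum_{x'\in L/mL}c_m(x')\,\e\bigl((x,x')/m\bigr).
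\]
This transform is a product of transforms on the factors $L/p^rL$, $p^r\,\|\,m$. Up to a unit in the additive character they are the ones in (9). The unit is harmless, since the functions (9) are invariant under $\Z_p^\times$. If we fix the components of $x$ away from $p$, then $c_m$ becomes a multiple of a function (9). The lattice $M\in\Lcal$ in question agrees with $L$ at $p$ and is given by (3) at the other primes. So Lemma 3 proves the invariance.

The translations, $SO^+(L_1)$ and $SL_2(\Z)$ generate $\Gamma_n$. Indeed the group they generate contains the copy of $SL_2(\Z)$ acting on $\omega$, and hence the opposite translations. By Eichler's criterion (\cite{GHS4}, Proposition 3.3) it is transitive on the primitive isotropic vectors of $II_{n,2}$. It also contains the full stabilizer of one of them. Thus $F_{f,\varphi}\in\Mcal_k(\Gamma_n)$.

For every $M\in\Lcal$ there is a $\gamma\in SO^+(V_1)$ with $\gamma L_1=\Z\times M\times\Z$. Then $\lambda=\gamma^{-1}\lambda_0$ is primitive and $L(\lambda)=M$. As the forms $f$ are linearly independent, the map is injective.

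Conversely every primitive $\lambda\in\Ccal\cap L_1$ arises in this way, because it lies in a hyperbolic plane that splits $L_1$. Let $F\in\Mcal_k(\Gamma_n)$ and extend it to an adelic form, with $K$ the stabilizer of $II_{n,2}$. If $h\in SO(V_0)(\A_f)$ and $M=hL$, then $h\in\gamma K$. So
\[
\partial F_h=\alpha_F(0)+\sum_{d\geq1}\alpha_F(d\lambda)q^d.
\]
This lies in $\Mcal_k(SL_2(\Z))$. We can therefore write it as $\sum_f\varphi_f(M)f$ with $\varphi_f\in\Acal$. Theorem 2 with $\Sigma=\emptyset$ gives $\varphi_f\in\Acal(f)$. Comparing coefficients we get $F=\sum_fF_{f,\varphi_f}$.
\end{proof}

Let $\sigma\in O(L)$ be a reflection. Then $\widehat\Gamma_n=\Gamma_n\cup\Gamma_n\sigma$ and $F_{f,\varphi}|_k\sigma=F_{f,\varphi\circ\sigma}$. We denote the eigenspaces of $\varphi\mapsto\varphi\circ\sigma$ by $\Acal(f)^\pm$.

\begin{theorem}
Let $k\equiv0\bmod4$, $k>0$, and $n=2k+2$. Then
\[
\dim\Mcal_k(\widehat\Gamma_n)=\dim\Mcal_k(SL_2(\Z)),\qquad\dim\Mcal_k(\widehat\Gamma_n,\det)=\dim\Scal_k(SL_2(\Z)).
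\]
\end{theorem}

\begin{proof}
By Theorem 3 we have to show that $\dim\Acal(f)^\pm=1$ for each cuspidal $f$. By (6) the eigenvalues of $s_p$ have the absolute values $p^{(k-1)/2-i}\neq1$. So $s_p$ is not conjugate in $SO_{2k}(\C)$ to its image under the outer automorphism. Hence $\sigma$ permutes the Hecke eigenspaces in $\Acal(f)$ without fixing any, and
\[
\dim\Acal(f)^+=\dim\Acal(f)^-.
\]

If $k=12$, then $\Acal(f)^-\neq\{0\}$, because $\Phi_{12}$ has the character $\det$. A function in this space vanishes on every lattice with a root. Only the Leech lattice remains, so the dimension is $1$.

In general $\Acal(f)$ is the sum of the eigenspaces with the standard parameter $\pi_f[k]$ in the notation of Chenevier and Lannes \cite{CL}. We use Arthur's multiplicity formula, which is due to Ta\"ibi \cite{T} for definite groups and is made explicit in \cite{CL}, \S8.5. For this parameter it gives the total multiplicity $2$, provided that $(-1)^{k/2}=1$. This holds here, so $\dim\Acal(f)=2$.
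\end{proof}

\begin{remarks}
a) For the Eisenstein series $f$, the form (10) is Gritsenko's lift of the theta series of $L$. For cuspidal $f$ and $\varphi\neq0$ the function $\varphi$ is not constant, so (10) does not satisfy the Maa{\ss} relations.

b) Let $k=12$ and $f=\Delta$. The function in $\Acal(\Delta)^-$ gives Borcherds' Fourier expansion of $\Phi_{12}$. The function in $\Acal(\Delta)^+$ corresponds to the combination of Niemeier lattices found by Borcherds, Freitag and Weissauer \cite{BFW} (cf. \cite{CL}). It gives a third form of weight $12$ for $\Gamma_{26}$, and these three forms are a basis.
\end{remarks}

\section{The modular variety}

Let $F\neq0$ be a modular form of any weight for $\widehat\Gamma_n$. Let $v=(l,x,m)\in L_1$ be primitive with $l,m\geq0$ and $lm\ge Q(x)$. We put
\[
\ord_vF=\min\{|(\lambda,v)|;\ \alpha_F(\lambda)\neq0\},
\]
using the bilinear form of $Q_1$. There is only one zero-dimensional cusp, so the orders along the toroidal boundary divisors are among these numbers. For isotropic $v$ we get the least index of a non-zero Fourier-Jacobi coefficient at the cusp belonging to $L(v)$.

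We need two known facts. The first follows from the description of the singularities and the branch divisors in \cite{GHS1}, \S\S1--2 (cf. also the appendix of \cite{M}). Let $\nu$ be even. Suppose that $F\in\Mcal_{n\nu}(\widehat\Gamma_n)$ vanishes to order at least $\nu$ on the mirrors of the roots, and that $\ord_vF\geq\nu$ for all $v$. Then $F$ defines a $\nu$-canonical form on a smooth projective model of $\widehat\Gamma_n\backslash\Hcal$.

The second fact is the formula of \cite{GHS2} for even $w$:
\begin{gather*}\tag{11}
\dim\Mcal_w(\widehat\Gamma_n)=\frac{2\rho}{n!}\,w^n+O(w^{n-1}),\qquad\rho=\frac{|B_{k+2}|}{k+2}\prod_{j=1}^{k+1}\frac{|B_{2j}|}{4j}.
\end{gather*}

\begin{theorem}
Let $n\equiv2\bmod8$ and $n\geq26$. Then $\widehat\Gamma_n\backslash\Hcal$ is of general type.
\end{theorem}

\begin{proof}
By Theorem 4 there is a form $0\neq\Phi\in\Mcal_k(\widehat\Gamma_n,\det)$. It vanishes on all mirrors. Its constant term is zero, so $\ord_v\Phi\geq1$ whenever $v$ is not isotropic.

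For the isotropic $v$ we count Fourier-Jacobi coefficients, following Tai \cite{Ta}. Take $\nu$ even and $w=(k+1)\nu$. At the cusp belonging to $M\in\Lcal$, a coefficient of index $m\geq1$ corresponds to a modular form of weight $w-k$ for $SL_2(\Z)$ with values in $\C[M/mM]^{O(M)}$. The latter space has dimension $m^{2k}/|O(M)|+O(m^{2k-1})$. By the valence formula, the dimension of the space of these modular forms is at most $w/12+1$ times as large.

The vanishing of all coefficients of index $m<\nu$ at all cusps therefore imposes at most
\[
\frac{\mu\,w\,\nu^{n-1}}{12(n-1)}+O(\nu^{n-1}),\qquad\mu=\sum_M\frac1{|O(M)|}=\frac{|B_k|}{2k}\prod_{j=1}^{k-1}\frac{|B_{2j}|}{4j},
\]
linear conditions. For $k\geq12$ each of the three factors in
\[
\frac\rho\mu=\frac{2k\,|B_{k+2}|}{(k+2)|B_k|}\cdot\frac{|B_{2k}|}{4k}\cdot\frac{|B_{2k+2}|}{4k+4}
\]
exceeds $1$. Moreover $(n-1)!\leq(n/2)^{n-1}=(k+1)^{n-1}$. So the main term of (11) is at least $2\mu w\nu^{n-1}/n$, which exceeds the number of conditions for large $\nu$.

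Hence there is a form $0\neq\Psi\in\Mcal_w(\widehat\Gamma_n)$ with $\ord_v\Psi\geq\nu$ for all isotropic $v$. The product $\Phi^\nu\Psi$ has weight $(n-1)\nu$. For every $t\geq1$, all elements of
\[
(\Phi^\nu\Psi)^t\cdot\Mcal_{t\nu}(\widehat\Gamma_n)
\]
define $t\nu$-canonical forms. By (11) the plurigenera grow like $t^n$.
\end{proof}

\end{document}
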